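\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hm}{\widehat{\mu}}
\newcommand{\hn}{\widehat{\nu}}

\begin{document}
\title{Weyl's metric theorem on self-similar and self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sequences $(\xi_n)$ in $\R^d$ for which $\xi_n\cdot x$ is uniformly
distributed mod 1 at almost every point of a fractal measure $\mu$. For an arbitrary
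self-affine measure, we prove that all separated sequences have this property if and
only if $\hm$ vanishes at infinity. No rate of decay is needed. For an arbitrary
self-similar measure, whether or not $\hm$ decays, we characterize the sets of
frequencies all of whose sequences have this property. For the middle-thirds Cantor set
the answer is a condition on ternary digits. The characterization comes from a substitute
for Bessel's inequality, which shows that small Fourier coefficients may be discarded
in a Davenport--Erd\H{o}s--LeVeque type criterion.
\end{abstract}

\maketitle

\section{Introduction}

Much is known about the distribution of $b^nx$ mod 1 when $x$ is a typical point of a
self-similar set. In this paper we replace $b^n$ by an arbitrary sequence. Correlations
between the characters $e^{2\pi i\xi_n\cdot x}$ are an obvious obstruction to uniform
distribution. We will show that for self-similar measures, ruling out this obstruction in
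a qualitative way already gives almost sure uniform distribution. For general
measures this is false.

\subsection{Weyl's theorem and Fourier decay}
Write $e(t)=e^{2\pi it}$ and $\hm(\xi)=\int e(\xi\cdot x)\,d\mu(x)$. We call a sequence
$(\xi_n)$ in $\R^d$ \emph{good for $\mu$} if $(\xi_n\cdot x)$ is uniformly distributed mod 1
for $\mu$-a.e.\ $x$. We call it \emph{separated} if $\inf_{m\ne n}\|\xi_m-\xi_n\|>0$.
Weyl's metric theorem \cite{Weyl} says that every separated sequence is good for Lebesgue measure.

A probability measure with the same property must be \emph{Rajchman}, that is,
$\hm(\xi)\to0$ as $\xi\to\infty$. In the other direction, by a theorem of Davenport,
Erd\H{o}s and LeVeque \cite{DEL}, $(\xi_n)$ is good for $\mu$ if for every $h\in\N$,
\begin{equation}\label{eq:DEL}
\sum_{N\ge1}\frac1{N^3}\sum_{m,n\le N}\big|\hm\big(h(\xi_m-\xi_n)\big)\big|<\infty .
\end{equation}
This requires a rate of decay. Kahane and Salem \cite{KS} asked whether the Rajchman
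property alone forces almost every point to be normal. Lyons \cite{Lyons} showed that it
does not.

\subsection{Uniform distribution in self-affine sets}

\subsubsection{Self-affine measures}
Let $f_i(x)=A_ix+t_i$, for $i$ in a finite set $\Lambda\ni1$, be invertible affine maps of
$\R^d$ which are contractions for a common norm. Let $K$ be their attractor and let $(p_i)$
be a probability vector with positive entries. The probability measure $\mu$ satisfying
$\mu=\sum_ip_i(f_i)_*\mu$ is called \emph{self-affine}, and \emph{self-similar} if the $f_i$
are similarities. We never impose a separation condition on the sets $f_i(K)$.

We say that $\mu$ has \emph{rank one} if the group generated by the $A_i$ is contained in
$\bigcup_{n\in\Z}A_1^n\mathcal K$ for some compact $\mathcal K\subset\mathrm{GL}_d(\R)$.
Every self-similar measure has rank one. So does every self-affine measure whose linear parts
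are powers of one matrix, for instance a Bernoulli measure on a Bedford--McMullen carpet.

\subsubsection{Earlier work}
Cassels \cite{Cassels} and Schmidt \cite{Schmidt} proved that $(b^n)$ is good for the
natural measure on the middle-thirds set when the integer $b\ge2$ is not a power of $3$.
Host \cite{Host} and Meiri \cite{Meiri} treated invariant measures of positive entropy and
sequences which are well distributed $p$-adically. For a non-atomic self-similar measure on
$\R$, the sequence $(b^n)$ is good as soon as one contraction ratio is multiplicatively independent
of $b$. This is due to Hochman and Shmerkin \cite{HS} under a separation condition, and to Algom,
Baker and Shmerkin \cite{ABS} in general. Dayan, Ganguly and Weiss \cite{DGW} treated powers
of an expanding integer matrix $D$ when all the $A_i$ are powers of $D$ and the translations
are irrational. They also asked about other linear parts. For the question of Kahane and
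Salem, the following was proved in \cite{ARW}.

\begin{thm}[Algom--Rodriguez Hertz--Wang]\label{thm:ARW}
If a self-similar measure on $\R$ is Rajchman, then $(b^n)$ is good for it, for every integer
$b\ge2$.
\end{thm}

See \cite{Algom} for a survey and \cite{CY} for recent quantitative results. All these theorems
use the arithmetic or the lacunarity of the sequence. For general sequences one has had to rely on
\eqref{eq:DEL} and on quantitative bounds for $\hm$. However, Baker and Banaji \cite{BB} showed
that the Fourier transform of a Rajchman self-similar measure can decay arbitrarily slowly.

\subsubsection{New results}
Our first result determines the self-affine measures for which Weyl's theorem holds. There is no
assumption on the linear parts.

\begin{thm}\label{thm:rajchman}
Let $\mu$ be a self-affine measure on $\R^d$. Every separated sequence is good for $\mu$ if and
only if $\mu$ is Rajchman. In that case, for all $\varepsilon,\Delta>0$ there are $C,c>0$ such that
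\begin{equation}\label{eq:tail}
\mu\Big\{x:\Big|\sum_{\xi\in\Xi}e(\xi\cdot x)\Big|>\varepsilon N\Big\}\le CN^{-c}
\end{equation}
for every set $\Xi$ of $N$ frequencies at mutual distance at least $\Delta$.
\end{thm}

A non-atomic self-similar measure on $\R$ is Rajchman unless its maps have a special form
involving a Pisot number \cite{Salem,LS1,Bremont,VY}; see \cite{Rapaport,FY} for higher
dimensions. When $d\ge2$ and $K$ is not a point, $\mu$ is also Rajchman if the $A_i$ generate a proximal and
totally irreducible group \cite{LS2}. Applying Theorem \ref{thm:rajchman} to the distinct integer
vectors $(D^{\mathsf T})^{n_j}k$, where $k\in\Z^d\setminus\{0\}$, we get the following, which
answers the question of \cite{DGW} for all Rajchman measures.

\begin{cor}
Let $\mu$ be a Rajchman self-affine measure, let $D$ be an ergodic endomorphism of $\T^d$, and let
$n_1<n_2<\cdots$ be positive integers. Then $(D^{n_j}x)$ is equidistributed in $\T^d$ for $\mu$-a.e.\ $x$.
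\end{cor}

The classical examples, such as the Cantor measure and its dilates, are not Rajchman. For them the
problem is to decide which frequencies can be used. Call an infinite set $\Xi\subset\R^d$ a
\emph{Weyl set for $\mu$} if every sequence of distinct elements of $\Xi$ is good for $\mu$.

\begin{thm}\label{thm:sets}
Let $\mu$ have rank one. An infinite set $\Xi\subset\R^d$ is a Weyl set for $\mu$ if and only if for all
$h\in\N$ and $\delta>0$,
\begin{equation}\label{eq:sets}
\sup_{\eta\in\R^d}\#\{\xi\in\Xi:|\hm(h\xi-\eta)|\ge\delta\}<\infty .
\end{equation}
\end{thm}

For $\xi\in\R$, let $w(\xi)$ be the least $k$ such that $\xi$ is within distance $1$ of a sum of $k$
numbers of the form $\pm3^j$ with $j\ge0$.

\begin{cor}\label{cor:cantor}
An infinite set $\Xi\subset\R$ is a Weyl set for the natural measure on the middle-thirds Cantor set
if and only if $\sup_{\eta}\#\{\xi\in\Xi:w(h\xi-\eta)\le k\}<\infty$ for all $h,k\in\N$.
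\end{cor}

For a single sequence much less than \eqref{eq:sets} is needed. The next criterion should be compared
with \eqref{eq:DEL}. It only counts the Fourier coefficients above a fixed threshold.

\begin{thm}\label{thm:criterion}
Let $\mu$ have rank one and let $(\xi_n)$ be any sequence in $\R^d$. Suppose that for all $h\in\N$ and
$\delta>0$ there is a set $I\subset\N$ of density one such that, for every $b>0$,
\[
\#\big\{(m,n)\in I^2:\ m,n\le N,\ |\hm(h(\xi_m-\xi_n))|\ge\delta\big\}=O\big(N^2(\log N)^{-b}\big).
\]
Then $(\xi_n)$ is good for $\mu$.
\end{thm}

\begin{cor}\label{cor:examples}
Let $\mu$ have rank one.
\begin{enumerate}
\item If $K$ lies in no hyperplane, then every separated sequence with
$\log\|\xi_n\|\le n^{o(1)}$ is good for $\mu$.
\item Let $d=1$ and let $\mu$ be non-atomic. Let $\xi_n>0$ be such that $\log\xi_n/\log|A_1|$ is uniformly
distributed mod $1$, and $\xi_n/\max_{m\le n-n^\gamma}\xi_m\to\infty$ for some $\gamma\in(0,1)$. Then
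$(\xi_n)$ is good for $\mu$.
\item Let $A_i=D^{-m_i}$, where $D$ is an expanding integer matrix and $m_i\in\N$. Suppose that no proper
closed subgroup of $\T^d$ contains all the points
\[
z_{ij}=(\mathbb I_d-D^{m_i})D^{m_j}t_j-(\mathbb I_d-D^{m_j})D^{m_i}t_i .
\]
Then for any positive integers $n_1<n_2<\cdots$, the sequence $(D^{n_j}x)$ is equidistributed in $\T^d$ for
$\mu$-a.e.\ $x$.
\end{enumerate}
\end{cor}

The growth condition in (1) is sharp (see \S\ref{sec:remarks}). For $d=1$ and polynomial growth, (1) can also be deduced
from Tsujii's estimate \cite{Tsujii}. Part (2) contains the results on $(b^n)$ quoted
above from \cite{Cassels,Schmidt,HS,ABS}, and it applies as well to $n!$ and to the partition function. The case
$n_j=j$ of (3) is the equidistribution theorem for fractals of \cite{DGW}.

Theorems \ref{thm:sets} and \ref{thm:criterion} rest on an inequality. Call a set $\Xi$
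\emph{$\delta$-uncorrelated} if $|\hm(\xi-\eta)|<\delta$ for all distinct $\xi,\eta\in\Xi$.

\begin{thm}\label{thm:bessel}
Let $\mu$ have rank one, let $0<\varepsilon\le1$ and let $0<\delta<\varepsilon^2$. There is $C>0$ with the following
property. Suppose $M\ge2$ and $\nu=\varphi\mu$, where $\|\varphi\|_{L^1(\mu)}\le1$ and $\|\varphi\|_{L^2(\mu)}\le M$.
Then every $\delta$-uncorrelated subset of $\{\xi:|\hn(\xi)|\ge\varepsilon\}$ has at most $M^C$ elements.
\end{thm}

The usual Hilbert space argument gives such a bound when $\delta<\varepsilon^2/(2M^2)$. The point is that here
$\delta$ does not depend on $M$. The statement is in the spirit of Chang's lemma \cite{Chang}.

Comparing a character with its conditional expectation by means of martingale differences is an idea from
\cite{HS,Hochman}, and it underlies Theorem \ref{thm:ARW}. To apply it to an arbitrary set of $N$ frequencies, we
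show that a typical element sees the others at $\gg\log N$ different scales. When $\hm$ does not decay,
we remove from each frequency a bounded number of vectors of Pisot type, and finish with the sunflower
argument of Erd\H{o}s and Rado \cite{ER}. Our use of Pisot's theorem to identify these vectors follows
\cite{Salem,Bremont,VY,Rapaport}.

\begin{rem}
We do not know whether Theorems \ref{thm:sets}, \ref{thm:criterion} and \ref{thm:bessel} hold without
the rank one assumption.
\end{rem}

\section{Preliminaries}

The letters $C,c$ denote positive constants which may change from line to line. They may depend on $\mu$ and on
fixed parameters such as $\varepsilon$ and $\delta$. They never depend on $N$, $L$, $M$ or on the frequencies.

\subsection{Conditional expectations of characters}
Frequencies are measured in the dual norm. Put $B_i=A_i^{\mathsf T}$, and fix $0<r_-\le r_+<1$ with
$r_-\|\xi\|\le\|B_i\xi\|\le r_+\|\xi\|$. For a word $w=w_1\cdots w_k$ let
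$f_w=f_{w_1}\circ\cdots\circ f_{w_k}$ and $B_w=B_{w_k}\cdots B_{w_1}$.

Let $\omega_1,\omega_2,\dots$ be independent with law $(p_i)$, and let $\F_k$ be the $\sigma$-algebra generated by the
first $k$ of them. Put $g_k=B_{\omega|k}$. The point $X=\lim f_{\omega|k}(0)$ has law $\mu$, and we write
$e_\xi=e(\xi\cdot X)$. If $\tau$ is a bounded stopping time, then $X=f_{\omega|\tau}(X')$, where $X'$ has law $\mu$
and is independent of $\F_\tau$. Hence
\begin{equation}\label{eq:cond}
\E[e_\xi\mid\F_\tau]=e\big(\xi\cdot f_{\omega|\tau}(0)\big)\,\hm(g_\tau\xi),
\qquad |\hm(\xi)|\le\E\,|\hm(g_\tau\xi)| .
\end{equation}
Since $K$ is bounded, there is $C_0>0$ such that
\begin{equation}\label{eq:lip}
\big|e_\xi-\E[e_\xi\mid\F_\tau]\big|\le C_0\|g_\tau\xi\|,\qquad |e_\xi-e_\eta|\le C_0\|\xi-\eta\| .
\end{equation}

\subsection{A martingale inequality}

\begin{lem}\label{lem:mart}
Let $\alpha,\beta>0$ and $T\in\N$. Let $F_0,\dots,F_n$ be complex random variables and let $J_k\in\F_k$ be
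events such that
\[
|F_k|\le2\cdot\one_{J_k},\qquad |\E[F_k\mid\F_k]|\le\alpha,\qquad |F_k-\E[F_k\mid\F_{k+T}]|\le\beta .
\]
Put $m=\sum_k\one_{J_k}$. Then for every $L\ge0$,
\[
\E\Big(\Big|\sum_kF_k\Big|-(\alpha+2\beta)m-\beta L\Big)_+\le Ce^{-cL},
\]
where $C$ and $c$ depend only on $\beta$ and $T$.
\end{lem}

\begin{proof}
Let $D_k=\E[F_k\mid\F_{k+T}]-\E[F_k\mid\F_k]$. Then $|F_k-D_k|\le(\alpha+\beta)\one_{J_k}$ and
$|D_k|\le4\cdot\one_{J_k}$. Along each residue class mod $T$, the $D_k$ are martingale differences. For $|z|=1$ and
$\theta=\beta/16$, Hoeffding's lemma gives
\[
\E[\exp(\theta\operatorname{Re}zD_k)\mid\F_k]\le\exp(8\theta^2\one_{J_k})=\exp(\theta\beta\one_{J_k}/2).
\]
Thus $\exp\big(\theta\sum(\operatorname{Re}zD_k-\beta\one_{J_k}/2)\big)$ has expectation at most $1$, the sum being
over one class. Apply Markov's inequality to each class and each $z\in\{\pm1,\pm i\}$. We obtain
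\[
\mathbb P\Big(\Big|\sum_kD_k\Big|>\beta(m+L')\Big)\le4Te^{-\beta^2L'/(32T)} .
\]
Now integrate over $L'\ge L$.
\end{proof}

\subsection{The scales seen from a point of a finite set}

\begin{lem}\label{lem:scales}
Fix any $\omega\in\Lambda^\N$ and $R>0$. Let $Y$ be a non-empty finite set of frequencies at mutual distance greater than $R$,
and put $\tau(x,y)=\min\{k:\|g_k(x-y)\|\le R\}$. Then
\[
\sum_{x\in Y}\#\{\tau(x,y):y\in Y\setminus\{x\}\}\ge c_0|Y|\log|Y|,
\]
where $c_0>0$ depends only on $d$ and $r_-$.
\end{lem}

\begin{proof}
Let $n_k(x)=\#\{y\in Y:\|g_k(x-y)\|\le R\}$. This increases from $1$ to $|Y|$. For $k\ge1$, let $Y_k$ be the set of $y\in Y$ with
$\tau(x,y)=k$ for some $x\in Y$. The sum in the statement equals $\sum_k|Y_k|$. Since $\log t\le t-1$,
\[
|Y|\log|Y|=\sum_{k\ge1}\sum_{x\in Y}\log\frac{n_k(x)}{n_{k-1}(x)}
\le\sum_{k\ge1}\sum_{y\in Y_k}\ \sum_{x:\,\tau(x,y)=k}\frac1{n_{k-1}(x)} .
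\]
In the innermost sum, $g_{k-1}x$ lies in the ball of radius $R/r_-$ about $g_{k-1}y$. Partition this ball into at most
$1/c_0$ sets of diameter at most $R$. The points $x$ which belong to one of these sets contribute at most $1$ in total.
\end{proof}

\section{Rajchman measures}

The time at which $g_k$ contracts a vector to a given size depends on $\omega$ and on the direction of the vector.
For this reason we pair the frequencies gradually, as $\omega$ is revealed.

\begin{proof}[Proof of Theorem \ref{thm:rajchman}]
If $\mu$ is not Rajchman, there is a separated sequence with $\hm(\xi_n)\to z\neq0$. The expectation of
$\frac1N\sum_{n\le N}e_{\xi_n}$ tends to $z$, so by dominated convergence the sequence is not good.

Now let $\mu$ be Rajchman and let $\varepsilon\in(0,1)$. Choose $R$ such that $|\hm(\xi)|\le\varepsilon$ for $\|\xi\|>r_-R$, and
then $T$ such that $C_0r_+^TR\le\varepsilon$. Let $Y$ be an ordered set of $N$ frequencies at mutual distance greater than $R$,
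with $N$ large. The $\tau(x,y)$ of Lemma \ref{lem:scales} are bounded stopping times. Put
$L=\lfloor\frac12c_0\varepsilon\log N\rfloor$.

At each time $k=1,2,\dots$, go through the points $x\in Y$ in order. If there is $y\in Y$ with $\tau(x,y)=k$ which has so far
been chosen fewer than $L$ times, let $x$ \emph{choose} the first such $y$. The choices at time $k$ are $\F_k$-measurable.
If $m_x$ is the total number of choices made by $x$, then $\sum_xm_x\le LN$.

Let $U$ be the set of points which in the end have been chosen fewer than $L$ times. If $x,y\in U$ are distinct, then $x$ makes a
choice at time $\tau(x,y)$, since $y$ is available. Suppose $|U|>\varepsilon N$. Then $|U|>\sqrt N$, and Lemma \ref{lem:scales}
applied to $U$ gives
\[
LN\ge\sum_{x\in U}m_x\ge c_0|U|\log|U|>\tfrac12c_0\varepsilon N\log N,
\]
which is false. So $|U|\le\varepsilon N$.

Set $F_k^x=e_{y-x}$ if $x$ chooses $y$ at time $k$, and $F_k^x=0$ if it makes no choice. Every $y\notin U$ is chosen exactly $L$
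times, so
\[
\Big|L\sum_{y\in Y}e_y-\sum_{x\in Y}e_x\sum_kF_k^x\Big|\le\varepsilon LN .
\]
When $x$ chooses $y$ at time $k$, we have $r_-R<\|g_k(y-x)\|\le R$. By \eqref{eq:cond} and \eqref{eq:lip},
Lemma \ref{lem:mart} applies to $(F^x_k)_k$ with $\alpha=\beta=\varepsilon$. Thus
$|\sum_kF_k^x|\le3\varepsilon m_x+\varepsilon L+Z_x$, where $Z_x\ge0$ and $\E Z_x\le Ce^{-cL}$. Summing over $x$ and dividing by $L$,
\begin{equation}\label{eq:plus}
\E\Big(\Big|\sum_{y\in Y}e_y\Big|-5\varepsilon N\Big)_+\le CN^{1-c}.
\end{equation}
We may take $c<1$, and after enlarging $C$ this holds for all $N$.

A set with mutual distances at least $\Delta$ can be partitioned into boundedly many sets with mutual distances greater than $R$.
So \eqref{eq:plus} holds for it too. Markov's inequality gives \eqref{eq:tail} with $6\varepsilon$ in place of $\varepsilon$.

Finally, let $(\xi_n)$ be separated and let $h\in\N$. The bound \eqref{eq:tail} is summable along
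$N=\lfloor(1+\varepsilon)^j\rfloor$. By the Borel--Cantelli lemma, and the trivial bound between consecutive such $N$,
\[
\limsup_{N\to\infty}\frac1N\Big|\sum_{n\le N}e_{h\xi_n}\Big|\le2\varepsilon\quad\text{a.s.}
\]
Since $\varepsilon$ is arbitrary, Weyl's criterion completes the proof.
\end{proof}

\section{When the Fourier transform does not decay}\label{sec:main}

In this section $\mu$ has rank one, and we prove Theorem \ref{thm:bessel}. Translating $\mu$ does not change the moduli of
Fourier coefficients, so we assume $t_1=0$. Then $0\in K$, and the linear span of $K$ is invariant under all the $A_i$.
Restricting to it preserves the rank one property. Hence we also assume that $K$ lies in no hyperplane.

\subsection{Scales}
Let $B=B_1$, let $G$ be the closed subgroup of $\mathrm{GL}_d(\R)$ generated by the $B_i$, and let $G^\circ$ be its identity
component. Let $S$ be the semigroup of all $B_w$, including the identity. Define
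\[
\chi(g)=\frac{\log|\det g|}{\log|\det B|},\qquad s(\xi)=\min\{n\in\Z:\|B^n\xi\|\le1\},\qquad s(0)=-\infty .
\]
We call $s(\xi)$ the \emph{scale} of $\xi$. We have $\chi(B_i)>0$, and the rank one assumption implies that the homomorphism
$\chi:G\to\R$ is proper. There is $C_1\ge\max_i\chi(B_i)$ such that for $g\in G$ and $\xi\ne0$,
\begin{equation}\label{eq:s}
|s(g\xi)-s(\xi)+\chi(g)|\le C_1,\qquad s(\xi\pm\eta)\le\max\{s(\xi),s(\eta)\}+C_1 .
\end{equation}
For the first inequality, note that $B^ngB^{-n-\lfloor\chi(g)\rfloor}$ lies in the compact set $\chi^{-1}[0,1]$.
Also, $\|\xi\|\le r_+^{\,n}$ whenever $s(\xi)\le-n\le0$. For $t\ge0$ define the bounded stopping time
\[
\tau(t)=\min\{k\ge0:\chi(g_k)\ge t\},\qquad\text{so that}\qquad t\le\chi(g_{\tau(t)})\le t+C_1 .
\]

\begin{lem}\label{lem:rho}
Every hyperplane is $\mu$-null, and $\rho=\sup\{|\hm(\xi)|:s(\xi)\ge0\}<1$.
\end{lem}

\begin{proof}
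The first assertion is standard. If it fails, consider the affine subspaces of positive measure and least possible dimension.
Their pairwise intersections are null, so those of largest measure form a finite non-empty family. By
$\mu=\sum p_i(f_i)_*\mu$, each $f_i$ permutes this family. Hence its union contains $K$. Some point of $K$ lies on exactly one member $W$,
so $f_w(K)\subset W$ for some word $w$. Then $K\subset f_w^{-1}W$, a contradiction.

It follows that $|\hm(\xi)|<1$ for $\xi\ne0$. If $s(\xi)\ge0$, then $g_{\tau(s(\xi))}\xi$ lies in a fixed compact subset of
$\R^d\setminus\{0\}$. Now use \eqref{eq:cond}.
\end{proof}

\begin{lem}\label{lem:dense}
The conjugations by elements of $G$ are uniformly bounded operators on the linear span of $G$. For every compact
$\mathcal C\subset G$ and $\eta>0$ there are $z\in G$ and $m\in\N$ such that each element of $\mathcal C$ is within $\eta$ of $z^{-1}B_u$ for some
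word $u$ of length at most $m$.
\end{lem}

\begin{proof}
The conjugates of $g\in G$ lie in the compact set $\chi^{-1}(\chi(g))$. Applying this to a basis of the span proves the first assertion.
In particular, conjugation by a suitable positive power of $B_i$ is as close to the identity as we wish.

For the second assertion we may assume that $\mathcal C$ is a finite set of products of the letters $B_i^{\pm1}$. We use induction on the
total number of inverse letters. If there are none, take $z$ to be the identity. Otherwise write one element as $g=aB_i^{-1}b$, where $B_i^{-1}$ is
its first inverse letter. Put $y=B_i^q$ and $g'=aB_i^{q-1}b$, with $q\ge1$ chosen so that $y^{-1}g'=(y^{-1}ay)B_i^{-1}b$ is within $\eta/2$ of $g$.
The set $\{g'\}\cup y(\mathcal C\setminus\{g\})$ has fewer inverse letters. Apply the induction hypothesis to it with $\eta/(2\|y^{-1}\|)$ in place of $\eta$. If this
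gives $z'$, take $z=z'y$.
\end{proof}

\subsection{Resonant vectors}
Call $a\ne0$ \emph{resonant} if $G^\circ$ fixes $a$, and there are a function $u$ of modulus one on the orbit $Ga$ and constants $C,c>0$ such that
\begin{equation}\label{eq:res}
|e(\xi\cdot t_i)\,u(B_i\xi)-u(\xi)|\le Ce^{-cs(\xi)}\qquad(\xi\in Ga,\ i\in\Lambda).
\end{equation}
Then all elements of $\pm Ga$ are resonant. For the middle-thirds set, every non-zero integer is resonant.

Suppose that $G^\circ$ fixes some $a\ne0$. By \eqref{eq:s}, $\chi$ is bounded on $G^\circ$, so it vanishes there. Thus $\chi$ is a proper homomorphism on the
discrete group $\Gamma=G/G^\circ$. This group is generated by the $B_i$ and acts on $Ga$. The sets $\chi^{-1}[t,t+1]\subset\Gamma$ have bounded cardinality, so
$Ga$ has boundedly many points of each scale.

Conjugacy classes in $\Gamma$ are finite, so some power $Z=B^q$, $q\ge1$, is central in $\Gamma$. The group $\Gamma/\langle Z\rangle$ is finite, so $S$ maps onto it.
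Therefore the image of $S$ in $\Gamma$ contains every $\gamma$ with $\chi(\gamma)\ge C_2$, for some $C_2>0$. It follows that
\begin{equation}\label{eq:hit}
\mathbb P(g_k\gamma=\gamma'\text{ in $\Gamma$ for some }k)\ge c\qquad\text{whenever }\chi(\gamma')\ge\chi(\gamma)+C_1+C_2 .
\end{equation}
Indeed, when the walk first reaches the level $\chi(\gamma')-C_1-C_2$, it needs one of finitely many elements of $S$ to arrive at $\gamma'$.

\begin{lem}\label{lem:harm}
Suppose $G^\circ$ fixes a non-zero vector. Let $H:\Gamma\to\mathbb C$ satisfy $|H|\le1$, and put
$\Delta H(\gamma)=\sum_ip_iH(B_i\gamma)-H(\gamma)$. If $n\ge0$ and $\chi(\gamma_1),\chi(\gamma_2)\le t-n$, then
\[
|H(\gamma_1)-H(\gamma_2)|\le Ce^{-cn}+2\sum_{\chi(\gamma)<t}|\Delta H(\gamma)| .
\]
\end{lem}

\begin{proof}
Run the walk $g_k\gamma_j$ until $\chi\ge t$. It visits no point twice, so the expected value of $H$ at the endpoint differs from $H(\gamma_j)$ by at most
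$\sum_{\chi(\gamma)<t}|\Delta H(\gamma)|$. Now observe the walk at its first passages over levels spaced $2C_1+C_2+1$ apart. By \eqref{eq:hit}, between
two consecutive passages it visits a prescribed power of $B$ with probability at least $c$, whatever its past. By Doeblin's coupling argument, the laws of the two endpoints are
within $Ce^{-cn}$ in total variation.
\end{proof}

We will use the following theorem of Pisot \cite{Pisot}; see also \cite[Chap.~VIII]{CasselsBook}. \emph{If a real sequence $(b_n)$ satisfies a linear
recurrence with constant coefficients, and $k_n$ are integers with $\sum|b_n-k_n|^2<\infty$, then $(k_n)$ eventually satisfies a linear recurrence with constant coefficients.}
In this situation $b_n-k_n$ is eventually linearly recurrent and tends to zero, so it decays exponentially.

\begin{prop}\label{prop:limit}
Let $\zeta_n\to\infty$ with $|\hm(\zeta_n)|\ge\varepsilon>0$, and suppose that $v_n=B^{s(\zeta_n)}\zeta_n$ converges to $v$. Then $v$ is resonant.
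\end{prop}

\begin{proof}
We have $v\neq0$, because $\|v_n\|>r_-$.

\emph{Step 1. For every compactly supported probability measure $\theta$ on $G$ and every $T$, there is $h\in G$ with}
\begin{equation}\label{eq:star}
-T-C_1\le\chi(h)\le-T\qquad\text{and}\qquad\int|\hm(hgv)|\,d\theta(g)\ge\varepsilon/2 .
\end{equation}
The admissible $h$ form a compact set, so we may assume that $\theta$ is uniform on a finite list $h_1,\dots,h_J$. Let $\eta>0$. Apply Lemma \ref{lem:dense} to a compact set
containing all conjugates of the $h_j$, and obtain $z$ and $m$.

Put $\varepsilon_l=\limsup_n\max_{|w|=l}|\hm(B_w\zeta_n)|$. By \eqref{eq:cond}, this is a non-decreasing sequence in $[\varepsilon,1]$. Choose $l$ with
$\varepsilon_{l+m}-\varepsilon_l<\frac\varepsilon4\min_ip_i^m$. Then choose a word $w$ of length $l$ and a subsequence along which $|\hm(B_w\zeta_n)|\to\varepsilon_l$.
For each $k\le m$, the number $|\hm(B_w\zeta_n)|$ is at most a weighted average of the numbers $|\hm(B_uB_w\zeta_n)|$ with $|u|=k$. Each of these is at most
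$\varepsilon_{l+m}+o(1)$, and each weight is at least $\min_ip_i^m$. So for large $n$,
\[
|\hm(B_uB_w\zeta_n)|\ge\varepsilon/2\qquad\text{for all }|u|\le m .
\]
Let $y_n=B_wB^{-s(\zeta_n)}$. For each $j$, choose $u$ such that $z^{-1}B_u$ is within $\eta$ of $y_nh_jy_n^{-1}$. Then
$h_{n,j}=y_n^{-1}z^{-1}B_uy_n$ is within $C\eta$ of $h_j$, and $|\hm(zy_nh_{n,j}v_n)|\ge\varepsilon/2$. Note that $\chi(zy_n)\to-\infty$. Stop the walk $g_kzy_n$ when it first
has $\chi\ge-T-C_1$, and average \eqref{eq:cond} over $j$. This gives an admissible $h$ with $\frac1J\sum_j|\hm(hh_{n,j}v_n)|\ge\varepsilon/2$. Letting $n\to\infty$ and then $\eta\to0$
proves \eqref{eq:star}.

\emph{Step 2. $G^\circ$ fixes $v$.} Otherwise $Yv\ne0$ for some $Y$ in the Lie algebra of $G$. We have
\[
\int_0^1|\hm(he^{tY}v)|^2\,dt=\iint\Big(\int_0^1e(P(t))\,dt\Big)d\mu(x)\,d\mu(y),\qquad P(t)=e^{tY}v\cdot h^{\mathsf T}(x-y).
\]
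The derivatives $P'$ lie in a fixed finite-dimensional space of analytic functions. Write $P'=\lambda Q$ with $Q$ in the unit sphere of this space. By compactness,
$\{t\in[0,1]:|Q(t)|<\eta\}$ has uniformly small measure when $\eta$ is small. Away from this set we integrate by parts, using a smooth cutoff in $Q/\eta$, and get $O_\eta(1/|\lambda|)$.
Thus the inner integral tends to zero uniformly as $|P'(0)|\to\infty$.

Now $P'(0)=hYv\cdot(x-y)$, and $hYv\to\infty$ as $\chi(h)\to-\infty$. By Lemma \ref{lem:rho} and compactness, thin neighborhoods of hyperplanes have uniformly small
measure. So $|P'(0)|\to\infty$ in $\mu\times\mu$-measure, and the displayed integral tends to zero as $\chi(h)\to-\infty$. This contradicts \eqref{eq:star}.

\emph{Step 3. Proof of \eqref{eq:res}.} Define $H(\gamma)=|\hm(\gamma v)|^2$ on $\Gamma$. Since $\hm(\xi)=\sum_ip_ie(\xi\cdot t_i)\hm(B_i\xi)$, we have
\[
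\Delta H(\gamma)=\sum_ip_i\,|e(\xi\cdot t_i)\hm(B_i\xi)-\hm(\xi)|^2,\qquad\xi=\gamma v .
\]
The expected sum of $\Delta H$ along the walk $g_k\gamma$ is at most $1$. Letting $\chi(\gamma)\to-\infty$ and using \eqref{eq:hit}, we get $\sum_\Gamma\Delta H<\infty$.
By Lemma \ref{lem:harm}, $H(\gamma)$ has a limit as $\chi(\gamma)\to-\infty$. By \eqref{eq:star}, with $\theta$ the point mass at the identity, this limit is positive.

Let $u_0=\hm/|\hm|$, with $u_0=1$ where $\hm=0$. We have shown that $e(\xi\cdot t_i)u_0(B_i\xi)-u_0(\xi)$ is square summable on $\{\xi\in Gv:s(\xi)\ge0\}$. Since $t_1=0$, so is
$u_0(Z\xi)-u_0(\xi)$. Since $Z$ commutes with $B_i$ on $Gv$, so is $e(Z\xi\cdot t_i)-e(\xi\cdot t_i)$. Hence, for $\xi\in Gv$, the sequence
\begin{equation}\label{eq:bn}
b_n=(Z^{-n-1}\xi-Z^{-n}\xi)\cdot t_i
\end{equation}
has square summable distances to $\Z$. It is linearly recurrent by the Cayley--Hamilton theorem, so by Pisot's theorem these distances decay exponentially. Thus
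$e(Z^{-n}\xi\cdot t_i)$ converges exponentially fast to a limit $\psi_i(\xi)$, and $\psi_i$ is $Z$-invariant. As $Gv$ is a finite union of $\langle Z\rangle$-orbits,
\[
|e(\xi\cdot t_i)-\psi_i(\xi)|\le Ce^{-cs(\xi)}\qquad(\xi\in Gv).
\]
Let $u$ be a pointwise limit of a subsequence of $u_0\circ Z^{-n}$ on the countable set $Gv$. Then $\psi_i(\xi)u(B_i\xi)=u(\xi)$, and \eqref{eq:res} follows.
\end{proof}

\subsection{Removing a resonant vector}
The next lemma says that a resonant character hardly depends on the part of $\omega$ well before its own scale.

\begin{lem}\label{lem:flat}
Let $\A=-\A$ be a finite union of orbits of resonant vectors, let $\A_+=\{a\in\A:s(a)\ge0\}$, and let $\ell\in\N$. There are $C,c>0$ such that the following
hold for all $t,T\ge0$.
\begin{enumerate}
\item If $\sigma$ is a sum of at most $\ell$ elements of $\A$ of scale at least $t+T$, and $s(\xi)\le t-T$, then
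\[
\big|\E[e_{\sigma+\xi}-\hm(\sigma)e_\xi\mid\F_{\tau(t)}]\big|\le Ce^{-cT}.
\]
\item If $\sigma$ and $\sigma'$ are sums of at most $\ell$ elements of $\A_+$, and each summand of $\sigma$ differs in scale by at least $T$ from each summand of $\sigma'$, then
\[
\big|\hm(\sigma-\sigma')-\hm(\sigma)\overline{\hm(\sigma')}\big|\le Ce^{-cT}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\A\ne\emptyset$ and that $T$ is large.

(1) Write $\sigma=\sum_ja_j$ and $\tau=\tau(t)$. Define $U(\gamma)=\prod_ju(\gamma a_j)$ on $\Gamma$. By \eqref{eq:res} and \eqref{eq:s},
\begin{equation}\label{eq:U}
|e(\gamma\sigma\cdot t_i)U(B_i\gamma)-U(\gamma)|\le Ce^{-c(t+T-\chi(\gamma))}.
\end{equation}
We have $e(\sigma\cdot f_{\omega|\tau}(0))=\prod_{k<\tau}e(g_k\sigma\cdot t_{\omega_{k+1}})$. Summing \eqref{eq:U} along the walk therefore gives
\[
|e(\sigma\cdot f_{\omega|\tau}(0))U(g_\tau)-U(1)|\le Ce^{-cT}.
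\]
Let $H(\gamma)=\hm(\gamma\sigma)/U(\gamma)$. Then $|\Delta H(\gamma)|$ is at most the right side of \eqref{eq:U}. Lemma \ref{lem:harm}, applied at the level $t+T/2$, gives
$|H(g_\tau)-H(1)|\le Ce^{-cT}$. Combining the two estimates with \eqref{eq:cond}, we find that $|\E[e_\sigma\mid\F_\tau]-\hm(\sigma)|\le Ce^{-cT}$. By \eqref{eq:lip}, $e_\xi$ is within $Ce^{-cT}$ of
$\E[e_\xi\mid\F_\tau]$. This proves (1).

(2) Order the summands of $\sigma$ and $-\sigma'$ by scale. Cut the list into maximal runs of terms coming from the same sum. Different runs are at least $T$ apart in scale.
Take expectations in (1), with $t$ in the middle of a gap and $T/2-O(1)$ in place of $T$, to split off the runs one at a time from the top. Up to an error $Ce^{-cT}$, each of $\hm(\sigma-\sigma')$,
$\hm(\sigma)$ and $\hm(-\sigma')$ is then the product of the values of $\hm$ at the sums of its runs.
\end{proof}

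From now on fix $\varepsilon\in(0,1]$ and put $\kappa=(1-\rho)\varepsilon/8$.

\begin{prop}\label{prop:split}
There are $T_0>0$ and a finite, possibly empty, union $\A=-\A$ of orbits of resonant vectors with the following property. If $s(\eta)\ge T_0$, then for some
$t\in[s(\eta)-T_0,s(\eta)]$ one of the following holds:
\begin{enumerate}
\item[(a)] $|\E[e_\eta\mid\F_{\tau(t)}]|\le\varepsilon/2$ everywhere;
\item[(b)] there is $a\in\A_+$ such that $s(\eta-a)\le t$ and $|\E[e_\eta-\hm(a)e_{\eta-a}\mid\F_{\tau(t)}]|\le\kappa$ everywhere.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Omega$ be the set of limit points of $B^{s(\zeta)}\zeta$ as $\zeta\to\infty$ with $|\hm(\zeta)|\ge\varepsilon/2$. It is compact, and by Proposition \ref{prop:limit} its elements are resonant.
For $v\in\Omega$, choose $T_v>C_1$ so that the bound in Lemma \ref{lem:flat}(1), for the set $\pm Gv$ with $\ell=1$ and $T=T_v$, is at most $\kappa$. The set
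\[
\mathcal N_v=\{v+\xi:s(\xi)\le s(v)-2T_v-2C_1\}
\]
is a neighborhood of $v$. Select finitely many $v$ such that the interiors of the $\mathcal N_v$ cover $\Omega$, and let $\A$ be the union of the corresponding sets $\pm Gv$. There is $T_1\ge0$ such that
$B^{s(\zeta)}\zeta$ lies in a selected $\mathcal N_v$ whenever $s(\zeta)\ge T_1$ and $|\hm(\zeta)|\ge\varepsilon/2$. Let $T_0$ exceed $T_1+2C_1$ and all the selected $T_v+C_1$.

Given $\eta$, first try $t=s(\eta)-T_1-2C_1$. Then $s(g_{\tau(t)}\eta)\ge T_1$. If (a) fails, then by \eqref{eq:cond} we have $\eta\in g\mathcal N_v$ for some $g\in G$ and some selected $v$. Put $a=gv$.
By \eqref{eq:s}, $s(\eta-a)\le s(a)-2T_v$, and hence $|s(a)-s(\eta)|\le C_1$. So (b) holds with $t=s(a)-T_v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bessel}}
Take $\A$ and $T_0$ from Proposition \ref{prop:split}. Let $\Sigma=\{\xi:|\hn(\xi)|\ge\varepsilon\}$. Call $y\in\Sigma$ \emph{terminal} if
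\[
|\hn(y-a)|<|\hn(y)|+\kappa\qquad\text{for all }a\in\A_+ .
\]
Since $|\hn|\le1$, every element of $\Sigma$ is the sum of a terminal frequency and at most $\ell=\lceil1/\kappa\rceil$ elements of $\A_+$.

\emph{Step 1. The terminal frequencies can be covered by $M^C$ unit balls.} Let $Y$ be a finite set of terminal frequencies at mutual distance greater than $1$. We must show that $|Y|\le M^C$.
Apply Lemma \ref{lem:scales} with $R=1$ and $\omega=(1,1,\dots)$. It gives $x\in Y$ such that $s(y-x)$ takes at least $c_0\log|Y|$ positive values as $y$ ranges over $Y$. So we can select
$y_1,\dots,y_L\in Y$, with $L\ge c\log|Y|-C$, such that:
\begin{itemize}
\item the scales of the $\eta_j=y_j-x$ are at least $T_0$ and more than $T_0+C_1$ apart;
\item all the $\eta_j$ satisfy the same alternative of Proposition \ref{prop:split}.
\end{itemize}
The levels given by that proposition are then more than $C_1$ apart. Hence the corresponding stopping times $\tau_1,\dots,\tau_L$ are distinct for every $\omega$.

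In case (a), put $V_j=e_{\eta_j}$ and $\alpha=\varepsilon/2$. Then $|\E[\varphi(X)e_xV_j]|=|\hn(y_j)|\ge\varepsilon$. In case (b), put $V_j=e_{\eta_j}-\hm(a_j)e_{\eta_j-a_j}$ and $\alpha=\kappa$. Since $y_j$ is terminal,
\[
|\E[\varphi(X)e_xV_j]|=|\hn(y_j)-\hm(a_j)\hn(y_j-a_j)|\ge(1-\rho)|\hn(y_j)|-\kappa\ge7\kappa .
\]
So in both cases there are constants $z_j$ of modulus one with
\begin{equation}\label{eq:lower}
\E\Big[\varphi(X)e_x\sum_jz_jV_j\Big]\ge(\alpha+4\kappa)L .
\end{equation}
The matrix $g_{\tau_j}$ maps the frequencies appearing in $V_j$ to vectors of scale at most $T_0+C_1$. By \eqref{eq:lip}, there is a constant $T$ with $|V_j-\E[V_j\mid\F_{\tau_j+T}]|\le\kappa$.
Apply Lemma \ref{lem:mart} to $F_k=\sum_j\one_{\{\tau_j=k\}}z_jV_j$, with $\beta=\kappa$ and $m=L$. It gives
\[
\Big|\sum_jz_jV_j\Big|\le(\alpha+3\kappa)L+W,\qquad0\le W\le2L,\qquad\E W\le Ce^{-cL}.
\]
Compare this with \eqref{eq:lower}, using $\|\varphi\|_1\le1$ for the first term and $\|\varphi\|_2\le M$ for the second. We get $\kappa L\le M(2CLe^{-cL})^{1/2}$. Hence $L\le C\log M$ and $|Y|\le M^C$.

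\emph{Step 2. A sunflower.} Let $\Xi\subset\Sigma$ be finite and $\delta$-uncorrelated. Choose $\beta\in(0,\varepsilon/3)$ with $(\varepsilon-3\beta)^2-3\beta>\delta$. By Step 1, the terminal frequencies can be covered by
$M^C$ balls of radius $\beta/C_0$. So for some $y\in\R^d$ and some $k\le\ell$, at least $M^{-C}|\Xi|$ elements of $\Xi$ are within $\beta/C_0$ of a vector $y+a_1+\dots+a_k$ with $a_i\in\A_+$. Replace them by these vectors.
By \eqref{eq:lip}, the new frequencies satisfy
\begin{equation}\label{eq:new}
|\hn(\xi)|\ge\varepsilon-\beta,\qquad|\hm(\xi-\xi')|<\delta+2\beta<1,
\end{equation}
the latter for any two which come from different elements of $\Xi$. In particular the tuples $(a_1,\dots,a_k)$ are distinct.

Now let $L=\lceil2M^2/\beta^2\rceil$. Choose $1\le T\le C\log M$ so that the bound in Lemma \ref{lem:flat}(2) is at most $\beta^2/(2M^2)$. We claim that for a suitable constant $C_3$, any family of more than $(C_3LT)^k$
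distinct tuples in $\A_+^k$, where $k\le\ell$, contains $L$ tuples of the following kind. They agree on some set of coordinates, and outside this set, entries of different tuples differ in scale by at least $T$.

The claim is vacuous for $k=0$. For $k\ge1$, take a maximal subfamily in which all entries of different tuples differ in scale by at least $T$. If it has at least $L$ members, we are done. Otherwise every tuple has an entry
whose scale is within $T$ of one of at most $kL$ given numbers. Since $\A$ has boundedly many points of each scale, a proportion at least $1/(C_3LT)$ of the tuples have the same entry in the same coordinate.
Delete this coordinate and use induction. This proves the claim.

Consequently, if $|\Xi|>M^C$ with $C$ large enough, we obtain $L$ frequencies $y'+\sigma_j$ which satisfy \eqref{eq:new}, and for which
\begin{equation}\label{eq:cov}
\big|\hm(\sigma_i-\sigma_j)-\hm(\sigma_i)\overline{\hm(\sigma_j)}\big|\le\frac{\beta^2}{2M^2}\qquad(i\ne j).
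\end{equation}

\emph{Step 3. A contradiction.} The left side of \eqref{eq:cov} is the modulus of the covariance of $e_{\sigma_i}$ and $e_{\sigma_j}$. So for any $z_j$ of modulus one,
\[
\Big\|\frac1L\sum_jz_j\big(e_{\sigma_j}-\hm(\sigma_j)\big)\Big\|_2^2\le\frac1L+\frac{\beta^2}{2M^2}\le\frac{\beta^2}{M^2}.
\]
Integrate against $\varphi(X)e_{y'}$ and choose the $z_j$ suitably. This gives
\[
\frac1L\sum_j\big|\hn(y'+\sigma_j)-\hn(y')\hm(\sigma_j)\big|\le\beta .
\]
At least two of the terms are at most $2\beta$. By \eqref{eq:new} and $|\hn(y')|\le1$, the corresponding indices $i\neq j$ have $|\hm(\sigma_i)|,|\hm(\sigma_j)|\ge\varepsilon-3\beta$. Then \eqref{eq:cov} gives
\[
|\hm(\sigma_i-\sigma_j)|\ge(\varepsilon-3\beta)^2-\beta>\delta+2\beta,
\]
contrary to \eqref{eq:new}. \qed

\section{Uniform distribution in fractals}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Fix $h\in\N$ and $\varepsilon\in(0,1)$, and take the set $I$ which corresponds to $\delta=\varepsilon^2/5$. Let $\pi_NN^2$ be the number of pairs in the hypothesis. Put
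\[
S_N(x)=\frac1N\sum_{n\in I,\,n\le N}e(h\xi_n\cdot x),\qquad E=\{|S_N|\ge\varepsilon\}.
\]
Suppose $\mu(E)>0$, and let $\varphi=\one_E\overline{S_N}/(\mu(E)|S_N|)$ and $\nu=\varphi\mu$. Then $\|\varphi\|_1=1$, $\|\varphi\|_2=\mu(E)^{-1/2}$ and $\int S_N\,d\nu\ge\varepsilon$. Hence the set
\[
J=\{n\in I:n\le N,\ |\hn(h\xi_n)|\ge\varepsilon/2\}
\]
has at least $\varepsilon N/2$ elements. Join distinct $m,n\in J$ by an edge if $|\hm(h(\xi_m-\xi_n))|\ge\delta$. Since $\delta<(\varepsilon/2)^2$, Theorem \ref{thm:bessel} shows that independent sets in this graph have at most
$(4/\mu(E))^C$ vertices. By Tur\'an's theorem, $\pi_NN^2\ge|J|^2(\mu(E)/4)^C$. That is,
\[
\mu\{|S_N|\ge\varepsilon\}\le C\pi_N^{\,c}.
\]
By hypothesis this is summable along $N=\lfloor(1+\varepsilon)^j\rfloor$. Since $I$ has density one, we conclude as in the proof of Theorem \ref{thm:rajchman}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
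If \eqref{eq:sets} holds, then for any sequence of distinct elements of $\Xi$ the number of pairs in Theorem \ref{thm:criterion} is $O(N)$.

Suppose \eqref{eq:sets} fails for some $h$ and $\delta$. Divide the plane into three sectors of angle $2\pi/3$. We find arbitrarily large finite sets $F\subset\Xi$, disjoint from any given finite set, such that
$|\sum_{\xi\in F}\hm(h\xi-\eta)|\ge\delta|F|/2$ for some $\eta$. Then $\E|\sum_{\xi\in F}e_{h\xi}|\ge\delta|F|/2$. List disjoint such sets, of rapidly increasing sizes, one after another. The Weyl averages of the resulting
sequence do not tend to zero in $L^1(\mu)$, so it is not good.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cantor}]
Here $|\hm(\xi)|=\prod_{j\ge1}|\cos(2\pi\xi/3^j)|$. Let $k_j$ be an integer nearest to $2\xi/3^j$, so that $k_0=\sum_{j\ge0}(k_j-3k_{j+1})3^j$. Each coefficient has modulus at most $2$. It vanishes unless
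$2\xi/3^j$ or $2\xi/3^{j+1}$ is at distance at least $1/4$ from $\Z$. So $|\hm(\xi)|\ge\delta$ implies $w(2\xi)=O_\delta(1)$. Thus the digit condition for $2h$ implies \eqref{eq:sets} for $h$.

Conversely, let $n$ be a sum of at most $k$ numbers $\pm3^j$. Then $\sum_{j\ge1}\operatorname{dist}(n/3^j,\Z)\le k/2$. Modulo $1$, each $n/3^j$ lies in the $k$-fold sumset of $\{0\}\cup\{\pm3^{-l}:l\ge1\}$. This is a compact set of
triadic rationals, so $\cos(2\pi\,\cdot)$ is bounded away from zero on it. Hence $|\hm(n)|\ge\delta_k$ for some $\delta_k>0$. Now suppose that many $\xi\in\Xi$ satisfy $h\xi-\eta=n_\xi+\theta_\xi$, with $n_\xi$ of this form and $|\theta_\xi|\le1$.
A fixed proportion of the $\theta_\xi$ lie within $\delta_k/(2C_0)$ of a single number $\theta$. These $\xi$ have $|\hm(h\xi-\eta-\theta)|\ge\delta_k/2$. So if the digit condition fails, then so does \eqref{eq:sets}.
\end{proof}

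\begin{proof}[Proof of Corollary \ref{cor:examples}]
In each case we verify the hypothesis of Theorem \ref{thm:criterion}. It involves only $|\hm|$, so we may assume $t_1=0$.

(1) Let $|\hm(\eta)|\ge\varepsilon$ and $s(\eta)\ge T_0$. Alternative (a) of Proposition \ref{prop:split} is impossible. So there is $a\in\A_+$ with $s(\eta-a)\le s(\eta)$ and $|\hm(\eta)|\le\rho|\hm(\eta-a)|+\kappa$. This forces
$|\hm(\eta-a)|\ge|\hm(\eta)|+\kappa$. By iteration, $\eta$ is within a bounded distance of a sum of at most $1/\kappa$ elements of $\A_+$, each of scale at most $s(\eta)+C_1$. Hence
$\{\|\eta\|\le R:|\hm(\eta)|\ge\varepsilon\}$ is covered by $O((\log R)^C)$ unit balls. The number of pairs is therefore at most $N^{1+o(1)}$.

(2) Let $\Omega$ be the compact set of limit points of $B^{s(\zeta)}\zeta$ as $\zeta\to\infty$ with $|\hm(\zeta)|\ge\delta$. We first check that $\Omega$ is countable. For $v\in\Omega$, consider \eqref{eq:bn} with $\xi=v$ and $t_i\ne0$.
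Then $b_n=Z^{-n}b_0=k_n+o(1)$ with $k_n\in\Z$. For large $n$, $k_{n+1}$ is the integer nearest to $k_n/Z$. So $b_0=\lim Z^nk_n$, and with it $v$, is determined by a single pair $(n,k_n)$.

Discard those $n$ for which $|\hm(h(\xi_n-\xi_m))|\ge\delta$ for some $m\le n-n^\gamma$. Along these $n$, the numbers $\log(h\xi_n)/\log|A_1|$ mod $1$ accumulate only on $\{\log|v|/\log|A_1|:v\in\Omega\}$, which is a compact null set.
So the discarded set has density zero. The number of remaining pairs is $O(N^{1+\gamma})$.

(3) We have $z_{ij}=D^{m_i+m_j}\big(f_if_j(0)-f_jf_i(0)\big)$. So the $z_{ij}$ are unchanged by the normalization $t_1=0$, and they lie in the span $W$ of $K$. We apply \S\ref{sec:main} on $W$, with frequencies taken
modulo $W^\perp$. Let $k\in\Z^d\setminus\{0\}$ and $\xi_n=(D^{\mathsf T})^nk$. It suffices to prove that $\hm(\xi_n-\xi_m)\to0$ as $n-m\to\infty$, uniformly in $m\ge0$. The number of pairs is then $O(N)$ along any subsequence.

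Suppose this fails along a sequence of pairs $(m,n)$. We may assume $n\equiv n_0\pmod{m_1}$ for a fixed $n_0\ge0$. Then $B^{(n-n_0)/m_1}(\xi_n-\xi_m)\to\xi_{n_0}$. By the hypothesis on the $z_{ij}$, the non-zero integer vector $\xi_{n_0}$ is not in $W^\perp$.
By Proposition \ref{prop:limit}, it is resonant. Apply \eqref{eq:res} along the two words $ij$ and $ji$, which have the same linear part. This shows that the distance from $B^{-l}\xi_{n_0}\cdot z_{ij}$ to $\Z$ tends to zero as $l\to\infty$.

The sequence $B^{-l}\xi_{n_0}\cdot z_{ij}$ satisfies the integer recurrence given by the characteristic polynomial of $D^{m_1}$. So its signed distances to $\Z$ eventually satisfy the same recurrence. All the roots have modulus greater than $1$, so these
distances eventually vanish. Thus for large $l$, the non-zero integer vector $B^{-l}\xi_{n_0}$ defines a character of $\T^d$ which is trivial on every $z_{ij}$. This is a contradiction.
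\end{proof}

\subsection{Further remarks}\label{sec:remarks}
Let $\mu$ be the natural measure on the middle-thirds set. It is invariant and mixing of all orders for $x\mapsto3x$ mod $1$, and $z=\hm(1)\ne0$. This shows that two of our hypotheses are sharp.

First, $\hm(3^n)=z$ for all $n\ge0$, while $\hm(3^n-3^m)\to|z|^2$ as $n-m\to\infty$. So with $\varepsilon=|z|$ and $\varphi=1$, the conclusion of Theorem \ref{thm:bessel} fails for every $\delta>\varepsilon^2$.

Second, let $(\xi_n)$ list the sums of $k$ distinct powers of $3$ in increasing order. Then $\log\xi_n=O(n^{1/k})$. The averages of $\hm(\xi_n)$ tend to $z^k\ne0$, so $(\xi_n)$ is not good. Hence $n^{o(1)}$ in
Corollary \ref{cor:examples}(1) cannot be replaced by any positive power of $n$.

\begin{thebibliography}{99}
\bibitem{Algom} A. Algom, Recent progress on pointwise normality of self-similar measures, arXiv:2504.18192.
\bibitem{ABS} A. Algom, S. Baker and P. Shmerkin, On normal numbers and self-similar measures, \emph{Adv. Math.} 399 (2022).
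\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, Pointwise normality and Fourier decay for self-conformal measures, \emph{Adv. Math.} 393 (2021).
\bibitem{BB} S. Baker and A. Banaji, Self-similar and self-conformal measures with slow Fourier decay, arXiv:2602.05593.
\bibitem{Bremont} J. Br\'emont, Self-similar measures and the Rajchman property, \emph{Ann. H. Lebesgue} 4 (2021).
\bibitem{CasselsBook} J. W. S. Cassels, \emph{An introduction to Diophantine approximation}, Cambridge Univ. Press, 1957.
\bibitem{Cassels} J. W. S. Cassels, On a problem of Steinhaus about normal numbers, \emph{Colloq. Math.} 7 (1959).
\bibitem{Chang} M.-C. Chang, A polynomial bound in Freiman's theorem, \emph{Duke Math. J.} 113 (2002).
\bibitem{CY} S. Chow and H. Yu, On a conjecture of Velani, arXiv:2610.28839.
\bibitem{DEL} H. Davenport, P. Erd\H{o}s and W. J. LeVeque, On Weyl's criterion for uniform distribution, \emph{Michigan Math. J.} 10 (1963).
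\bibitem{DGW} Y. Dayan, A. Ganguly and B. Weiss, Random walks on tori and normal numbers in self-similar sets, arXiv:2002.00455.
\bibitem{ER} P. Erd\H{o}s and R. Rado, Intersection theorems for systems of sets, \emph{J. London Math. Soc.} 35 (1960).
\bibitem{FY} D.-J. Feng and T.-H. Yi, On the Rajchman property of homogeneous self-affine measures, arXiv:2609.23474.
\bibitem{Hochman} M. Hochman, A short proof of Host's equidistribution theorem, arXiv:2103.08938.
\bibitem{HS} M. Hochman and P. Shmerkin, Equidistribution from fractal measures, \emph{Invent. Math.} 202 (2015).
\bibitem{Host} B. Host, Nombres normaux, entropie, translations, \emph{Israel J. Math.} 91 (1995).
\bibitem{KS} J.-P. Kahane and R. Salem, Distribution modulo 1 and sets of uniqueness, \emph{Bull. Amer. Math. Soc.} 70 (1964).
\bibitem{LS1} J. Li and T. Sahlsten, Trigonometric series and self-similar sets, \emph{J. Eur. Math. Soc.} 24 (2022).
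\bibitem{LS2} J. Li and T. Sahlsten, Fourier transform of self-affine measures, \emph{Adv. Math.} 374 (2020).
\bibitem{Lyons} R. Lyons, The measure of non-normal sets, \emph{Invent. Math.} 83 (1986).
\bibitem{Meiri} D. Meiri, Entropy and uniform distribution of orbits in $\T^d$, \emph{Israel J. Math.} 105 (1998).
\bibitem{Pisot} C. Pisot, La r\'epartition modulo 1 et les nombres alg\'ebriques, \emph{Ann. Scuola Norm. Sup. Pisa} 7 (1938).
\bibitem{Rapaport} A. Rapaport, On the Rajchman property for self-similar measures on $\R^d$, \emph{Adv. Math.} 403 (2022).
\bibitem{Salem} R. Salem, Sets of uniqueness and sets of multiplicity, \emph{Trans. Amer. Math. Soc.} 54 (1943).
\bibitem{Schmidt} W. M. Schmidt, On normal numbers, \emph{Pacific J. Math.} 10 (1960).
\bibitem{Tsujii} M. Tsujii, On the Fourier transforms of self-similar measures, \emph{Dyn. Syst.} 30 (2015).
\bibitem{VY} P. Varj\'u and H. Yu, Fourier decay of self-similar measures and self-similar sets of uniqueness, \emph{Anal. PDE} 15 (2022).
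\bibitem{Weyl} H. Weyl, \"Uber die Gleichverteilung von Zahlen mod. Eins, \emph{Math. Ann.} 77 (1916).
\end{thebibliography}

\end{document}
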